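\documentclass[11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb,enumitem}
\usepackage[colorlinks,citecolor=cyan,linkcolor=magenta]{hyperref}
\usepackage{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Lim}{Lim}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{cor}[thm]{Corollary}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}

\theoremstyle{remark}
\newtheorem{example}{Example}

\begin{document}

\title[Taut foliations and nested surfaces]{Taut foliations and nested surfaces:\\ hyperbolic knots of large depth}
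\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that depth is unbounded among hyperbolic knots. For each $n$ we construct a genus one hyperbolic knot whose exterior has volume $O(n)$ and carries no taut foliation of depth less than $n$. We do the same for closed hyperbolic 3-manifolds with prescribed homology. The knots of large depth found by Cantwell and Conlon are satellites. Our lower bound comes from a homology-to-isotopy theorem for leaves, which lets higher genus surfaces play the role of their companion tori.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact, oriented, irreducible 3-manifold with empty or toral boundary. If $b_1(M)>0$, then by a theorem of Gabai \cite{Gab83} $M$ carries a taut foliation of \emph{finite depth}. In such a foliation the compact leaves have depth $0$, the leaves spiraling only onto these have depth $1$, and so on up to some last stage. The least depth of a taut foliation of $M$ is the \emph{depth of $M$}, and the depth of a knot is that of its exterior. Depth zero is equivalent to fibering over the circle, so depth measures how badly $M$ fails to fiber.

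Cantwell and Conlon \cite{CC91} proved that there are knots of arbitrarily large depth. Their knots are satellites. Whether \emph{hyperbolic} knots, or closed hyperbolic manifolds with $b_1>0$, can have arbitrarily large depth has to our knowledge been open since then. We show that they can.

The obstruction is easy to describe informally. A \emph{nest of length $m$} in $M$ is a chain of submanifolds
\[
M=B_0\supset B_1\supset\dots\supset B_m
\]
in which $\del B_1,\dots,\del B_m$ are incompressible surfaces of genus two, the layers they cut $B_1$ into contain no essential annuli or tori, and each map $H_1(B_k)\to H_1(B_{k-1})$ is zero. The $B_k$ with $k\ge1$ are called \emph{blocks}. See Definition \ref{def_nest} for the precise conditions.

Our results are as follows.

\begin{thm}\label{thma}
Hyperbolic manifolds can have arbitrarily large depth. More precisely:
\begin{enumerate}[label=(\roman*)]
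\item There are a constant $c$ and hyperbolic knots $K_1,K_2,\ldots\subset S^3$ of genus one such that
\[
n\le \depth(K_n)\le cn\qquad\text{and}\qquad \vol(S^3-K_n)\le cn .
\]
\item For every closed, connected, oriented 3-manifold $Y$ there are a constant $c_Y$ and closed hyperbolic manifolds $M_1,M_2,\dots$ with $H_*(M_n)\cong H_*(Y)$, $\depth(M_n)\ge n$, and $\vol(M_n)\le c_Yn$.
\end{enumerate}
\end{thm}

\begin{thm}[Main theorem]\label{thmb}
Let $M$ be a compact, oriented, hyperbolic 3-manifold with empty or toral boundary, containing a nest of length $2n$. Then every taut foliation $\F$ of $M$ of finite depth has depth at least $n$. If $M$ is closed and $k\le n$, then $B_{2k}$ can be isotoped off any finite collection of leaves of $\F$ of depth less than $k$.
\end{thm}

We assign depth $\infty$ to a manifold with no taut foliation of finite depth, so part (ii) of Theorem \ref{thma} is of interest when $b_1(Y)>0$. The foliations are only assumed to be $C^0$, and no condition is placed on their compact leaves or on their boundary behavior beyond transversality.

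The second sentence of Theorem \ref{thmb} is the reason for the first. A leaf that meets a block compactly is homologically invisible in the next block, and we promote this to the statement that it can be isotoped off the one after that. This makes the leaves of the next depth compact there, and the argument repeats. Two examples show what was known and where the difficulty lies.

\begin{example}
The knots of Cantwell and Conlon are iterated Whitehead doubles. The exterior of such a knot contains a chain of companion exteriors, each nulhomologous in the one before. A surface that enters a nulhomologous companion exterior can be rerouted along the companion torus at no cost in Euler characteristic. In a hyperbolic manifold every available detour has positive cost, and the cost grows with the number of sheets being rerouted.
\end{example}

\begin{example}
Kobayashi \cite{Kob96} constructed a hyperbolic knot admitting no taut foliation of depth one. In the other direction, Brittenham \cite{Bri01} constructed hyperbolic knots of depth one and arbitrarily large volume. So large volume does not force large depth. Theorem \ref{thma} shows that depth can nevertheless grow linearly with volume.
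\end{example}

\subsection{Related work on depth}\label{sec_related}

Finite depth foliations continue to be studied, most recently through their transverse pseudo-Anosov flows; see for instance \cite{LT26}. The general results we know about the depth of hyperbolic manifolds are upper bounds. Our theorems bear on two of them.

\begin{itemize}
\item Juh\'asz \cite{Juh10} bounds the depth of a genus $g$ knot $K$ by a linear function of $\log\operatorname{rank}\widehat{HFK}(K,g)$. For our knots this rank is at most exponential in $n$ (Lemma \ref{lem_upper}). Hence his bound is optimal up to a multiplicative constant, even among hyperbolic knots of genus one.

\item By work of Agol and Wise \cite{Ago08,Ago13,Wis21}, every finite volume hyperbolic 3-manifold has a finite cover of depth zero. The next corollary shows that in our examples abelian covers reduce depth only slowly.
\end{itemize}

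\begin{cor}\label{corc}
Let $M$ be $M_n$ or the exterior of $K_n$. If $\widehat M\to M$ is a finite regular cover whose deck group is solvable of derived length $\ell$, then $\depth(\widehat M)\ge n-\lceil \ell/2\rceil$.
\end{cor}

\subsection{Homology to isotopy}

Our strategy resembles that of Landry \cite{Lan22}, who shows that a veering triangulation carries every taut surface whose homology class lies over the associated face of the Thurston norm ball. He \emph{flattens} the surface onto a fixed 2-complex, where it becomes a combination of plates with weights of both signs. An Euler class count over patches of nonpositive index then restricts its shape, and a minimization argument turns the homological hypothesis into an isotopy.

Here the fixed complex is the boundary of a block, the surfaces are compact pieces of leaves, and the conclusion is disjointness from a smaller block. We use no theorem from \cite{Lan22}, and veering triangulations do not appear.

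Several other ingredients have a long history. Comparing a leaf with a homologous surface by means of the Euler class is due to Thurston \cite{Thu86}. Exploiting submanifolds that norm-minimizing surfaces must avoid is familiar from \cite{Gab87}, and iterating a nulhomologous embedding to raise depth is the idea of \cite{CC91}. Our nests are built with a theorem of Myers \cite{Mye93}, who used similar chains of handlebodies to study contractible open 3-manifolds \cite{Mye99}.

\subsection{Applicability, methods, and outline}

The proof of Theorem \ref{thmb} rests on one comparison. Inside a block, a nulhomologous union of pieces of leaves splits into \emph{sheets}, and each sheet can be flattened onto the boundary of the block in two complementary ways. The boundary has Euler characteristic $-2$, so one of the two flattenings has Euler characteristic at least $-1$. Leaves of taut foliations minimize complexity, so the same is true of the sheet. But a surface entering two consecutive layers has Euler characteristic at most $-2$. The rest of the work is to apply this to infinitely many noncompact leaves at once.

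The method determines the depth of $K_n$ only up to a constant factor. We do not know whether every integer is the depth of a hyperbolic knot, nor whether depth is always bounded above by a linear function of volume.

Section \ref{sec_bkgd} contains background on depth, the Euler class, and excellent manifolds. In Section \ref{sec_nests} we define and construct nests. Flattening is carried out in Section \ref{sec_flat}. Section \ref{sec_lam} reduces questions about laminations to questions about finitely many compact surfaces. We prove the theorems for closed manifolds in Section \ref{sec_finish}, and for manifolds with boundary in Section \ref{sec_boundary}.

\section{Background}\label{sec_bkgd}

Manifolds are oriented, and homology has integer coefficients unless stated otherwise. A compact 3-manifold with empty or toral boundary is \textbf{hyperbolic} if its interior has a complete hyperbolic metric of finite volume.

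\subsection{Foliations and depth}

A \textbf{foliation} of $M$ is a cooriented $C^0$ foliation by surfaces, transverse to $\del M$. It is \textbf{taut} if every leaf meets a closed transversal. On a closed manifold we may assume that the leaves are smooth with continuously varying tangent planes \cite{Cal01}, and the leaves of a taut foliation are $\pi_1$-injective \cite{Nov65,Sol84}. A compact leaf of a taut foliation is nonseparating.

The \textbf{limit set} $\Lim(L)$ of a leaf $L$ consists of the limits in $M$ of sequences that leave every compact subset of $L$. It is a closed union of leaves, and it is empty exactly when $L$ is compact. Compact leaves have \textbf{depth} $0$. A noncompact leaf has depth $k$ if the largest depth of a leaf in its limit set is $k-1$, all of these depths being defined. A foliation has \textbf{finite depth} if all its leaves have a depth and these are bounded. Its depth is then their maximum.

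Let $L$ be a leaf of a finite depth foliation. A leaf of least depth in $\overline L$ has empty limit set, so $\overline L$ contains a compact leaf. Also $L$ is disjoint from $\Lim(L)$. Therefore $\overline L$ is a single plaque near each point of $L$, and $\overline L$ is nowhere dense in $M$.

\subsection{The Euler class}

A compact oriented surface embedded in $M$ is \textbf{leafwise} if each of its components is a $\pi_1$-injective subsurface of a leaf, has the orientation of that leaf, and is not a disk. The next lemma is a relative form of Thurston's theorem that compact leaves minimize the norm \cite{Thu86}. It is classically proved by counting the indices of tangencies. Since our foliations are $C^0$ and our surfaces have boundary in the interior of $M$, we deduce it from the Milnor--Wood inequality instead.

\begin{lemma}[Euler class count]\label{lem_euler}
Let $\F$ be a taut foliation of finite depth of a closed 3-manifold $M$, all of whose compact leaves have negative Euler characteristic. Let $P$ be a leafwise surface. Let $R\subset M$ be a compact oriented surface with no disk or sphere components, such that $\del R=\del P$ as sets and $[R]=\pm[P]$ in $H_2(M,\del P)$. Then $-\chi(P)\le-\chi(R)$.
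\end{lemma}

\begin{proof}
By Candel's theorem \cite{Can93}, the leaves admit continuously varying hyperbolic metrics provided every nonzero invariant transverse measure has negative Euler characteristic. Given our hypothesis on compact leaves, it suffices to check that no noncompact leaf $L$ lies in the support of such a measure. The leaf $L$ accumulates on a compact leaf $L_0$. Take a point $x\in L$ very close to $L_0$, on a compact transversal through $L_0$. If $x$ were fixed by each of a finite set of generators for the holonomy of $L_0$, then $L$ would be compact. So some holonomy map of $L_0$ moves $x$ toward $L_0$. Iterating it gives infinitely many disjoint images of a small interval about $x$, so this interval has measure zero.

A taut foliation with hyperbolic leaves has a universal circle \cite[\S 6]{CD03}. This is an action $\rho\colon\pi_1(M)\to\operatorname{Homeo}^+(S^1)$ together with, for each leaf $\lambda$ of the lifted foliation of $\widetilde M$, a monotone degree one map $S^1\to\del_\infty\lambda$ that is equivariant for the stabilizer of $\lambda$. Let $e_b\in H^2_b(M;\R)$ be the bounded Euler class of $\rho$. The bounded cohomology of $\del P$ vanishes in positive degrees, so $e_b$ lifts uniquely to $H^2_b(M,\del P;\R)$. Let $e\in H^2(M,\del P;\R)$ be the image of this lift.

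If $\Sigma$ is a component of $P$ or $R$, then $\langle e,[\Sigma]\rangle$ is the bounded Euler number of the restriction of $\rho$ to $\pi_1(\Sigma)$. We use three properties of this number; see \cite[\S 4]{BIW14} and \cite{Ghy87}. Its absolute value is at most $-\chi(\Sigma)$. It is invariant under semiconjugacy. With the appropriate sign convention, it equals $-\chi(\Sigma)$ for the holonomy of a complete hyperbolic structure on $\intr\Sigma$ compatible with the orientation. For a component of $P$ with negative Euler characteristic, $\rho$ is semiconjugate to such a holonomy, by means of the map $S^1\to\del_\infty\lambda$. An annulus contributes zero. Hence
\[
-\chi(P)=\langle e,[P]\rangle=|\langle e,[R]\rangle|\le-\chi(R).\qedhere
\]
\end{proof}

\subsection{Excellent manifolds}\label{sec_excellent}

A compact connected 3-manifold with nonempty boundary, other than a ball, is \textbf{excellent} if it is irreducible, its boundary is incompressible, and every properly embedded incompressible annulus or torus in it is boundary parallel.

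Suppose a connected manifold is obtained by gluing excellent manifolds along whole boundary components of genus at least two. The usual innermost curve arguments show that the gluing surfaces are incompressible, and that the result is excellent if it has boundary. If it is closed, it is irreducible and atoroidal. It is then not Seifert fibered, because a horizontal surface would cut it into $I$-bundles. So it is hyperbolic by Thurston's hyperbolization theorem for Haken manifolds \cite{Thu82}.

\begin{theorem}[{Myers \cite[Theorem 1.1]{Mye93}}]
Let $X$ be a compact connected oriented 3-manifold. Let $J\subset X$ be a nonempty, compact, properly embedded 1-manifold meeting each sphere component of $\del X$ in at least two points. Then $J$ is homotopic rel $\del J$ to a properly embedded 1-manifold with excellent exterior.
\end{theorem}

\begin{corollary}\label{cor_myers}
Let $X$ be a compact connected oriented 3-manifold with no sphere boundary components. Then $\intr X$ contains a genus two handlebody $V$ which is nulhomotopic in $X$ and has excellent exterior.
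\end{corollary}

\begin{proof}
Remove the interior of a ball from $X$, and let $J$ be a pair of arcs parallel into the resulting sphere. Apply Myers' theorem, and let $V$ be the union of the ball with regular neighborhoods of the two new arcs.
\end{proof}

\section{Nests: definition and preliminaries}\label{sec_nests}

\subsection{Definition of \emph{nest}}

\begin{definition}\label{def_nest}
Let $M$ be a compact connected 3-manifold. A \textbf{nest of length $m$} in $M$ is a chain $M=B_0\supset B_1\supset\dots\supset B_m$ of compact connected 3-manifolds, each in the interior of the previous one, such that for $1\le k\le m$:
\begin{enumerate}[label=(\alph*)]
\item $\del B_k$ is a connected surface of genus two, incompressible in $M$;
\item the \textbf{layer} $W_k=B_k-\intr B_{k+1}$ is excellent, where $B_{m+1}=\varnothing$;
\item the map $H_1(B_k)\to H_1(B_{k-1})$ is zero.
\end{enumerate}
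We call $B_1,\dots,B_m$ the \textbf{blocks} of the nest.
\end{definition}

These conditions are preserved by ambient isotopy. When a foliation is present, \emph{isotoping the nest} means moving the blocks while the foliation stays fixed.

\begin{lemma}[no leaf in a block]\label{lem_noleaf}
If $M$ is closed, then no block contains a leaf of a taut foliation of finite depth.
\end{lemma}

\begin{proof}
Otherwise $B_1$ contains a compact leaf $T$, and after adding a collar to $B_1$ we may assume $T\subset\intr B_1$. If $T$ separated $B_1$, then one side would miss the connected surface $\del B_1$, and $T$ would separate $M$. This is impossible by tautness. So some loop in $B_1$ crosses $T$ exactly once. But by (c) every loop in $B_1$ is nulhomologous in $M$.
\end{proof}

\begin{lemma}[no block in a product]\label{lem_noproduct}
No block lies in a submanifold $U\subset M$ that is homotopy equivalent to an orientable surface.
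\end{lemma}

\begin{proof}
Suppose that $B_k\subset U$ and that $U\simeq\Sigma$. By (a), the closed surface group $\pi_1(\del B_k)$ injects into $\pi_1(\Sigma)$. Hence $\Sigma$ is closed and the map $\del B_k\to\Sigma$ is homotopic to a finite covering. Then $[\del B_k]\neq 0$ in $H_2(U)$, although $\del B_k$ bounds $B_k$.
\end{proof}

\subsection{Long nests in the 3-sphere}\label{sec_construction}

Let $V$ be a handlebody of genus two. Using Corollary \ref{cor_myers}, fix orientation-preserving embeddings
\[
i\colon V\to S^3\qquad\text{and}\qquad j\colon V\to\intr V
\]
with excellent exteriors $E$ and $W$ respectively, where $j$ is nulhomotopic. Given $n\ge1$, put
\[
V_k=i\circ j^{\,2n-k}(V),\qquad B_k=S^3-\intr V_k\qquad(1\le k\le 2n).
\]
Then $V_1\subset\dots\subset V_{2n}$ and $B_1\supset\dots\supset B_{2n}$.

The innermost manifold $B_{2n}$ is $E$, and the other layers are copies of $W$. By Section \ref{sec_excellent}, $B_1$ is excellent and every $\del B_k$ is incompressible in $B_1$. Under Alexander duality, the map $H_1(B_{k+1})\to H_1(B_k)$ becomes the restriction $H^1(V_{k+1})\to H^1(V_k)$, which is zero because $j$ is nulhomotopic. This proves the first claim of the following lemma.

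\begin{lemma}[standard nests]\label{lem_standard}
Suppose $B_1$ is embedded in the interior of a compact connected 3-manifold $M$ so that $\pi_1(B_1)\to\pi_1(M)$ is injective and $H_1(B_1)\to H_1(M)$ is zero. Then $B_1,\dots,B_{2n}$ form a nest of length $2n$ in $M$.

Moreover, identify $\del B_1$ with $\del V$ by means of $i\circ j^{\,2n-1}$. Then any fixed triangulation of $\del V$ extends to a triangulation of $B_1$ with $O(n)$ tetrahedra.
\end{lemma}

\begin{proof}
For the second claim, triangulate $\del E$ and both components of $\del W$ by the images of the given triangulation. Extend over $E$ and $W$ once and for all, and glue $E$ to $2n-1$ copies of $W$.
\end{proof}

\section{Flattened surfaces}\label{sec_flat}

\subsection{Conventions and minimal position}\label{sec_conventions}

From now until the end of Section \ref{sec_induction} we assume the following:
\begin{itemize}
\item $M$ is closed, connected, and irreducible;
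\item $\F$ is a taut foliation of $M$ of finite depth whose compact leaves have negative Euler characteristic;
\item $M=B_0\supset\dots\supset B_m$ is a nest.
\end{itemize}

In this section we fix $k\ge0$ with $2k+2\le m$, and write
\[
C=B_{2k},\qquad B=B_{2k+1},\qquad B'=B_{2k+2}.
\]
Let $Q$ be a leafwise surface which is properly embedded in $C$. Let $S=\del B_{2k+1}\cup\dots\cup\del B_m$. By an isotopy of $C$ fixing $\del C$, make $S$ transverse to $Q$ with as few curves of intersection as possible. We call this \textbf{minimal position}.

\begin{lemma}[no disks or annuli]\label{lem_noannuli}
In minimal position, every curve of $Q\cap S$ is essential in $M$. For each $j>2k$, every component of $Q\cap W_j$ has nonempty boundary and Euler characteristic at most $-1$.
\end{lemma}

\begin{proof}
The components of $Q$ and $S$ are $\pi_1$-injective in $M$. So a curve of $Q\cap S$ that is inessential in $M$ bounds disks in both surfaces. Since $C$ is irreducible, an innermost disk argument would then reduce the number of curves. This proves the first claim. It follows that the components of $Q\cap W_j$ are $\pi_1$-injective and are not disks. None of them is closed, by Lemma \ref{lem_noleaf}.

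If one of them were an annulus, it would be parallel into $\del W_j$, since $W_j$ is excellent. Pushing $S$ across the region of parallelism would reduce the number of curves.
\end{proof}

\subsection{The flattening process}

Every loop in $B$ is nulhomologous in $C$, so it has algebraic intersection number zero with $Q$. Counting signed intersections along paths from a basepoint therefore defines a \textbf{height} function
\[
h\colon B-Q\to\mathbb Z .
\]
It is locally constant, and it increases by one on crossing $Q$ in the direction of the coorientation. The \textbf{sheet} $Q_t$ is the union of the components of $Q\cap B$ across which $h$ jumps from $t$ to $t+1$. Each component of $Q\cap B$ lies in exactly one sheet. By Lemma \ref{lem_noannuli}, each sheet is a leafwise surface.

A \textbf{patch} is the closure of a component of $\del B-Q$. Each patch has a height. No patch is a disk, so each has nonpositive Euler characteristic, and these add up to $\chi(\del B)=-2$. Let $R_t^+$ be the union of the patches of height greater than $t$, and let $R_t^-$ be the union of the others. We call $R_t^+$ and $R_t^-$ the two \textbf{flattenings} of $Q_t$. They are subsurfaces of $\del B$ with common boundary $\del Q_t$.

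\begin{lemma}[sheets are small]\label{lem_sheets}
Every sheet satisfies $\chi(Q_t)\ge-1$. The same is true of every component of $Q\cap B$.
\end{lemma}

\begin{proof}
The closure of $\{h>t\}$ is a compact 3-manifold with boundary $Q_t\cup R_t^+$, and the coorientation points into it along all of $Q_t$. Hence $[R_t^+]=\pm[Q_t]$ in $H_2(M,\del Q_t)$. The closure of $\{h\le t\}$ shows the same for $R_t^-$. Applying Lemma \ref{lem_euler} to both flattenings gives
\[
-2\chi(Q_t)\le-\chi(R_t^+)-\chi(R_t^-)=-\chi(\del B)=2 .
\]
The components of $Q_t$ have nonpositive Euler characteristic, so the bound passes to each of them.
\end{proof}

\begin{proposition}[homology to isotopy]\label{prop_hti}
Let $Q$ be a leafwise surface properly embedded in $B_{2k}$, where $2k+2\le m$. After an isotopy of the nest supported in $\intr B_{2k}$, the block $B_{2k+2}$ is disjoint from $Q$.
\end{proposition}

\begin{proof}
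Put $S$ in minimal position, and suppose a component $P$ of $Q\cap B$ meets $B'$. By Lemma \ref{lem_noleaf}, $P$ is not closed, so it also meets $\del B$. Thus $S$ cuts $P$ into at least two pieces, one in $W_{2k+1}$ and one in $W_{2k+2}$. Every piece has Euler characteristic at most $-1$ by Lemma \ref{lem_noannuli}. So $\chi(P)\le-2$, contradicting Lemma \ref{lem_sheets}.
\end{proof}

\section{Laminations}\label{sec_lam}

A \textbf{lamination} will mean a closed, nowhere dense union of leaves of $\F$. For example, the closure of any finite union of leaves is a lamination. A closed surface can be made transverse to a lamination by an arbitrarily small isotopy, in which its tangencies with $\F$ are pushed into the complementary regions (compare \cite{GO89}). The three lemmas below are standard in substance. We prove them because we need their exact statements for $C^0$ foliations.

\subsection{Compact leaves}

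Let $\Lambda$ be a lamination. Let $N\subset M$ be either a compact 3-manifold whose boundary is transverse to $\Lambda$, or a closed oriented surface transverse to $\Lambda$. The \textbf{leaves of $\Lambda\cap N$} are the components of the intersections of $N$ with leaves of $\Lambda$. The first part of the next lemma is due to Haefliger \cite{Hae62}.

\begin{lemma}[compact leaves]\label{lem_compact}
Let $Z$ be the union of the compact leaves of $\Lambda\cap N$.
\begin{enumerate}[label=(\roman*)]
\item $Z$ is compact.
\item Each leaf $P$ of $Z$ has a neighborhood in $Z$ consisting of parallel copies of $P$.
\item There is a finite union $Q$ of leaves of $Z$ such that every component of $N-Q$ that meets $Z$ is a product $P\times(0,1)$, with $P$ a leaf of $Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
The leaves of $Z$ represent only finitely many classes in $H^1(N)$. Indeed, any finite collection of them is dual to the edges of a graph of first Betti number at most $b_1(N)$, and the edges of such a graph represent at most $6b_1(N)+1$ cohomology classes.

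For (i), suppose that points of compact leaves $P_1,P_2,\dots$ converge to a point of a noncompact leaf $P$. We may assume that the $P_i$ all represent the same class. Some short compact transversal in $N$ meets $P$ infinitely often, and it meets $P_1$ only finitely often. So it has a subarc that misses $P_1$ and has both endpoints in $P$. Close this subarc up by a path in $P$, and tilt the result slightly. We obtain a positive closed transversal $\delta\subset N$ that meets $P$ and misses $P_1$. For large $i$ the loop $\delta$ meets $P_i$, necessarily with positive algebraic intersection number. This is a contradiction.

For (ii), choose a thin collar $P\times[-1,1]$ in $N$ whose fibers are transverse to the leaves. Let $x\in Z$ be a point of one fiber $\tau$, very close to $P$. Each of a finite set of generators for the holonomy of $P$ must fix $x$. Otherwise, iterating that generator or its inverse would give infinitely many points of $\tau$ on the compact leaf through $x$. Hence this leaf is a graph over $P$ in the collar.

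For (iii), choose an interval $I\subset\tau$ about $P$ whose endpoints are not in $\Lambda$, so short that all leaves of $Z$ meeting $I$ are graphs over $P$. These leaves form an open subset of $Z$, and by (i) there is a lowest and a highest among them. Every leaf of $Z$ in the product region between these two is again a graph. Cover $Z$ by finitely many such open sets, and let $Q$ be the union of their lowest and highest leaves.
\end{proof}

\subsection{Trivial circles}

\begin{lemma}[no trivial circles]\label{lem_circles}
Let $\Lambda$ be a lamination and let $S$ be a closed, connected, oriented, incompressible surface of positive genus, transverse to $\Lambda$. Then $S$ is isotopic to a surface $S'$ transverse to $\Lambda$ such that $S'\cap\Lambda\subset S\cap\Lambda$ and every circle leaf of $\Lambda\cap S'$ is essential in $S'$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_compact}(i) and (ii), the union of the inessential circle leaves of $\Lambda\cap S$ is compact. Each such circle $c$ bounds a disk in its leaf of $\F$, so it has trivial holonomy, and the nearby leaves of $\F$ meet $S$ in parallel circles. Since $\Lambda$ is nowhere dense, $c$ lies in the interior of a disk in $S$ bounded by one of these parallel circles, chosen outside $\Lambda$. Finitely many such disks $E_1,\dots,E_r$ cover all the inessential circles.

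Each $\del E_i$ bounds a disk in a leaf of $\F$ outside $\Lambda$. These leaf disks are pairwise nested or disjoint. Let $D$ be the union of the maximal ones, enlarged slightly so that $\del D$ misses $S$. Perturb $D$ away from the curves $\del E_i$ to be transverse to $S$, keeping it disjoint from $\Lambda$.

Now take a circle of $S\cap D$ that is innermost in $D$. It bounds a disk in $S$, and we replace this disk by a parallel copy of the subdisk of $D$. Since $M$ is irreducible, this is an isotopy. Repeating, we obtain a surface $S'$ disjoint from $D$. It is obtained from $S$ by replacing finitely many disjoint disks with disks that miss $\Lambda$. Each curve $\del E_i$ lies in $D$, so it lies in one of the discarded disks. As $S$ is not a sphere, so does all of $E_i$.
\end{proof}

\subsection{Filling laminations}

\begin{lemma}[filling laminations]\label{lem_filling}
There is a lamination $\Lambda$ such that each component of $M-\Lambda$ is homotopy equivalent to an orientable surface.
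\end{lemma}

\begin{proof}
Choose a flow transverse to $\F$. Cover $M$ by the interiors of finitely many boxes $D^2\times[0,1]$ whose horizontal disks lie in leaves and whose vertical segments lie in orbits. Let $\Lambda$ be the closure of the union of the leaves containing the tops and bottoms of the boxes.

Let $U$ be a component of $M-\Lambda$. The orbit through each $x\in U$ meets $\Lambda$ in both directions. Let $r(x)$ be the first point of $\Lambda$ on the backward orbit of $x$. The plaque through $r(x)$ borders a gap of $\Lambda$, so near $x$ the map $r$ is projection along orbits to this plaque. Thus $r$ exhibits $U$ as a bundle of open intervals over an open subset of a leaf.
\end{proof}

\section{Finishing the proof for closed manifolds}\label{sec_finish}

\subsection{The induction on depth}\label{sec_induction}

\begin{theorem}\label{thm_induction}
Under the assumptions of Section \ref{sec_conventions}, let $\Lambda$ be a lamination and suppose $0\le 2k\le m$. Then the nest can be isotoped so that $B_{2k}$ is disjoint from every leaf of $\Lambda$ of depth less than $k$.
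\end{theorem}

\begin{proof}
There is nothing to prove when $k=0$. Suppose that $2k+2\le m$ and that $C=B_{2k}$ is disjoint from the leaves of $\Lambda$ of depth less than $k$. We call these the \emph{old} leaves.

\medskip

\textbf{Step 1.} We improve the position of $\del C$; if $k=0$ we skip this step. Push $\del C$ slightly into $C$ and make it transverse to $\Lambda$. Then apply Lemma \ref{lem_circles}, extending the isotopy to the whole nest. Now every circle leaf of $\Lambda\cap\del C$ is essential in $\del C$, and hence in $M$. The old leaves still miss $\del C$. By Lemma \ref{lem_noleaf} none of them lies inside $C$, so they still miss $C$.

\medskip

\textbf{Step 2.} Let $Z$ be the union of the compact leaves of $\Lambda\cap C$. If $L\subset\Lambda$ is a leaf of depth $k$, then $\Lim(L)$ consists of old leaves and therefore misses $C$. So $L\cap C$ is a compact subset of $L$, and $L\cap C\subset Z$. It thus suffices to isotope $B_{2k+2}$ off $Z$ within $C$.

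\medskip

\textbf{Step 3.} Let $Q\subset Z$ be the compact surface given by Lemma \ref{lem_compact}(iii), oriented by the leaves. By Step 1 its boundary curves are essential in $M$, so $Q$ is leafwise. By Proposition \ref{prop_hti}, an isotopy supported in $\intr C$ makes $B_{2k+2}$ disjoint from $Q$. This block then lies in a single component of $C-Q$. By Lemma \ref{lem_noproduct} that component is not a product, so it misses $Z$.
\end{proof}

\begin{corollary}\label{cor_depth}
Under the assumptions of Section \ref{sec_conventions}, if $m=2n$ then $\F$ has depth at least $n$.
\end{corollary}

\begin{proof}
Suppose every leaf has depth less than $n$, and let $\Lambda$ be the lamination of Lemma \ref{lem_filling}. By Theorem \ref{thm_induction} with $k=n$, the block $B_{2n}$ can be isotoped into a component of $M-\Lambda$. This contradicts Lemma \ref{lem_noproduct}.
\end{proof}

If $M$ is closed and hyperbolic, then it is irreducible and the compact leaves of any taut foliation have negative Euler characteristic. So Corollary \ref{cor_depth} proves the first claim of Theorem \ref{thmb} for closed manifolds. The second claim is Theorem \ref{thm_induction}, applied to the closure of the given leaves.

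\subsection{Closed examples}

\begin{proof}[Proof of Theorem \ref{thma}(ii)]
By Corollary \ref{cor_myers}, $Y$ contains a nulhomotopic genus two handlebody $H$ with excellent exterior $X$. We will replace $H$ by the manifold $B_1$ of Section \ref{sec_construction}, whose boundary we identify with $\del V$ as in Lemma \ref{lem_standard}.

Since $S^3=V_1\cup B_1$, the map $H_1(\del V)\to H_1(B_1)$ is onto, and its kernel $A$ is a Lagrangian direct summand. A class lies in $A$ exactly when it has linking number zero with every cycle in $\intr V_1$. These cycles bound in $V_2$, so the linking numbers can be computed in the pair $(V_2,V_1)\cong(V,j(V))$. Therefore $A$ does not depend on $n$.

Mapping classes act transitively on Lagrangian direct summands. So we can fix one gluing map $\del V\to\del X$, compatible with orientations, that takes $A$ to the kernel $A'$ of $H_1(\del H)\to H_1(H)$. Let $M_n=X\cup B_1$ be the result of this gluing. Both pieces are excellent, so $M_n$ is hyperbolic and $\pi_1(B_1)$ injects.

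By Mayer--Vietoris, $H_1(M_n)$ and $H_1(Y)$ are both the quotient of $H_1(X)$ by the image of $A'$. Poincar\'e duality then gives $H_*(M_n)\cong H_*(Y)$. The image of $H_1(B_1)$ in $H_1(M_n)$ equals that of $H_1(\del X)$. This is zero, since $H$ is nulhomotopic in $Y$. By Lemma \ref{lem_standard}, $M_n$ contains a nest of length $2n$, so $\depth(M_n)\ge n$.

Neither $X$ nor the gluing map depends on $n$, so the same lemma gives a triangulation of $M_n$ with $O(n)$ tetrahedra. By the Gromov--Thurston theorem \cite{Thu82}, hyperbolic volume is at most a universal constant times the number of tetrahedra.
\end{proof}

\section{The case with boundary}\label{sec_boundary}

\subsection{Doubling}

\begin{proof}[Proof of Theorem \ref{thmb}]
It remains to treat the case $\del M\ne\varnothing$. Let $\F$ be a taut foliation of $M$ of finite depth. Doubling gives a taut foliation $D\F$ of the closed manifold $DM$. Since $M$ is irreducible and $\del M$ is incompressible, $DM$ is irreducible and $\pi_1(M)$ injects into $\pi_1(DM)$. So the blocks in one copy of $M$ form a nest of length $2n$ in $DM$.

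The folding map $DM\to M$ sends each leaf of $D\F$ properly onto a leaf of $\F$, and sends limit sets onto limit sets. By induction it preserves the depth of leaves. A compact leaf of $\F$ is nonzero in $H_2(M,\del M)$ by tautness, and so has negative Euler characteristic because $M$ is hyperbolic. The same then holds for the compact leaves of $D\F$. Corollary \ref{cor_depth} shows that $D\F$, and hence $\F$, has depth at least $n$.
\end{proof}

\subsection{Knots}

Fix an identification $V=F\times[-1,1]$, where $F$ is a torus with one boundary component. In the notation of Section \ref{sec_construction}, define
\[
F_n=i\circ j^{\,2n-1}(F\times\{0\}),\qquad K_n=\del F_n .
\]
Thus $F_n$ is a genus one Seifert surface with regular neighborhood $V_1$. Let $X_n$ be the exterior of $K_n$. Cutting $X_n$ along $F_n$ gives a copy of $B_1$. Its boundary is the union of two copies $F^+$ and $F^-$ of $F$ and an annulus $\gamma$ coming from $\del X_n$.

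\begin{lemma}\label{lem_knots}
The knot $K_n$ is hyperbolic of genus one, and $X_n$ contains a nest of length $2n$.
\end{lemma}

\begin{proof}
The surfaces $F^\pm$ are $\pi_1$-injective in $\del B_1$ and hence in $B_1$. So $\pi_1(X_n)$ is an HNN extension of $\pi_1(B_1)$, and both $F_n$ and $B_1$ are $\pi_1$-injective in $X_n$. A loop in $B_1$ misses $F_n$, so it is nulhomologous in $X_n$. After shrinking $B_1$ into the interior of $X_n$, Lemma \ref{lem_standard} provides the nest. In particular $X_n$ contains a closed incompressible surface of genus two. So $X_n$ is not Seifert fibered, and $K_n$ is a nontrivial knot of genus one.

Let $T\subset X_n$ be an incompressible torus meeting $F_n$ minimally. The excellent manifold $B_1$ has no torus boundary, so it contains no incompressible torus. Hence $F_n$ cuts $T$ into incompressible annuli, each parallel to an annulus $A\subset\del B_1$. By minimality $A$ does not lie in $F^+$ or $F^-$. So $A$ consists of $\gamma$ together with boundary collars in $F^+$ and $F^-$.

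The pieces of $T$ are therefore nested about $\gamma$. Both boundary curves of the innermost piece come from the curve of $T\cap F_n$ closest to $\del F_n$. This piece closes up to a boundary parallel torus, which must be all of $T$. Thus $X_n$ is atoroidal, and it is hyperbolic by \cite{Thu82}.
\end{proof}

\begin{lemma}\label{lem_upper}
The rank of $\widehat{HFK}(K_n,1)$ is at most exponential in $n$, and $\depth(K_n)=O(n)$.
\end{lemma}

\begin{proof}
We use two results of Juh\'asz. First, $\widehat{HFK}(K_n,1)$ is isomorphic to the sutured Floer homology $SFH(B_1,\gamma)$ \cite{Juh08}. Second, if this group has rank less than $2^{k+1}$, then $X_n$ has a taut foliation of depth at most $2k+1$ transverse to its boundary \cite{Juh10}. So it suffices to bound the rank.

By Lemma \ref{lem_standard}, $B_1$ has a triangulation with $t=O(n)$ tetrahedra in which $F^-$ is a subcomplex. Collapse away the tetrahedra, starting from faces outside $F^-$. Thicken the remaining 2-complex to a handle decomposition relative to $F^-$, and cancel the 0-handles against a spanning forest of 1-handles rooted in $F^-$. This gives a sutured Heegaard diagram with at most $4t$ curves $\beta$, each meeting the $\alpha$ curves in at most three points in total. The diagram is admissible because $H_2(B_1)=0$, and it has at most $3^{4t}$ generators.
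\end{proof}

\begin{proof}[Proof of Theorem \ref{thma}(i)]
By Lemma \ref{lem_knots} and Theorem \ref{thmb}, $K_n$ is a genus one hyperbolic knot of depth at least $n$. The upper bound on depth is Lemma \ref{lem_upper}. Finally, $X_n$ is obtained by gluing a fixed copy of $F\times[-1,1]$ to $B_1$. By Lemma \ref{lem_standard} it has a triangulation with $O(n)$ tetrahedra, which bounds its volume as before.
\end{proof}

We end with the statement about covers from Section \ref{sec_related}.

\begin{proof}[Proof of Corollary \ref{corc}]
We may assume $\ell<2n$. Condition (c) of Definition \ref{def_nest} says that $\pi_1(B_k)$ lies in the commutator subgroup of $\pi_1(B_{k-1})$. Hence $\pi_1(B_\ell)$ lies in the $\ell$th derived subgroup of $\pi_1(M)$, and $B_\ell$ lifts homeomorphically to $\widehat M$. The corresponding lifts of $B_{\ell+1},\dots,B_{2n}$ form a nest of length $2n-\ell$ in the hyperbolic manifold $\widehat M$. Discard the first block if this length is odd, and apply Theorem \ref{thmb}.
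\end{proof}

\begin{thebibliography}{BIW14}

\bibitem[Ago08]{Ago08}
I. Agol, \emph{Criteria for virtual fibering}, J. Topol. \textbf{1} (2008), 269--284.

\bibitem[Ago13]{Ago13}
I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves, and J. Manning, Doc. Math. \textbf{18} (2013), 1045--1087.

\bibitem[Bri01]{Bri01}
M. Brittenham, \emph{Free genus one knots with large volume}, Pacific J. Math. \textbf{201} (2001), 61--82.

\bibitem[BIW14]{BIW14}
M. Burger, A. Iozzi, and A. Wienhard, \emph{Higher Teichm\"uller spaces: from $\mathrm{SL}(2,\R)$ to other Lie groups}, Handbook of Teichm\"uller theory, Vol. IV, Eur. Math. Soc., 2014, 539--618.

\bibitem[Cal01]{Cal01}
D. Calegari, \emph{Leafwise smoothing laminations}, Algebr. Geom. Topol. \textbf{1} (2001), 579--585.

\bibitem[CD03]{CD03}
D. Calegari and N. Dunfield, \emph{Laminations and groups of homeomorphisms of the circle}, Invent. Math. \textbf{152} (2003), 149--204.

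\bibitem[Can93]{Can93}
A. Candel, \emph{Uniformization of surface laminations}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{26} (1993), 489--516.

\bibitem[CC91]{CC91}
J. Cantwell and L. Conlon, \emph{Depth of knots}, Topology Appl. \textbf{42} (1991), 277--289.

\bibitem[Gab83]{Gab83}
D. Gabai, \emph{Foliations and the topology of 3-manifolds}, J. Differential Geom. \textbf{18} (1983), 445--503.

\bibitem[Gab87]{Gab87}
D. Gabai, \emph{Foliations and the topology of 3-manifolds. II}, J. Differential Geom. \textbf{26} (1987), 461--478.

\bibitem[GO89]{GO89}
D. Gabai and U. Oertel, \emph{Essential laminations in 3-manifolds}, Ann. of Math. (2) \textbf{130} (1989), 41--73.

\bibitem[Ghy87]{Ghy87}
\'E. Ghys, \emph{Groupes d'hom\'eomorphismes du cercle et cohomologie born\'ee}, The Lefschetz centennial conference, Part III, Contemp. Math. \textbf{58}, Amer. Math. Soc., 1987, 81--106.

\bibitem[Hae62]{Hae62}
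A. Haefliger, \emph{Vari\'et\'es feuillet\'ees}, Ann. Scuola Norm. Sup. Pisa (3) \textbf{16} (1962), 367--397.

\bibitem[Juh08]{Juh08}
A. Juh\'asz, \emph{Floer homology and surface decompositions}, Geom. Topol. \textbf{12} (2008), 299--350.

\bibitem[Juh10]{Juh10}
A. Juh\'asz, \emph{The sutured Floer homology polytope}, Geom. Topol. \textbf{14} (2010), 1303--1354.

\bibitem[Kob96]{Kob96}
T. Kobayashi, \emph{Example of hyperbolic knot which do not admit depth 1 foliation}, Kobe J. Math. \textbf{13} (1996), 209--221.

\bibitem[Lan22]{Lan22}
M. P. Landry, \emph{Veering triangulations and the Thurston norm: homology to isotopy}, Adv. Math. \textbf{396} (2022); arXiv:2006.16328.

\bibitem[LT26]{LT26}
M. P. Landry and S. J. Taylor, \emph{The Transverse Finiteness Conjecture for pseudo-Anosov flows via universal circles}, arXiv:2611.33320.

\bibitem[Mye93]{Mye93}
R. Myers, \emph{Excellent 1-manifolds in compact 3-manifolds}, Topology Appl. \textbf{49} (1993), 115--127.

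\bibitem[Mye99]{Mye99}
R. Myers, \emph{Contractible open 3-manifolds which non-trivially cover only non-compact 3-manifolds}, Topology \textbf{38} (1999), 85--94.

\bibitem[Nov65]{Nov65}
S. P. Novikov, \emph{The topology of foliations}, Trudy Moskov. Mat. Obshch. \textbf{14} (1965), 248--278.

\bibitem[Sol84]{Sol84}
V. V. Solodov, \emph{Components of topological foliations}, Math. USSR-Sb. \textbf{47} (1984), 329--343.

\bibitem[Thu82]{Thu82}
W. P. Thurston, \emph{Three-dimensional manifolds, Kleinian groups and hyperbolic geometry}, Bull. Am. Math. Soc. (N.S.) \textbf{6} (1982), 357--381.

\bibitem[Thu86]{Thu86}
W. P. Thurston, \emph{A norm for the homology of 3-manifolds}, Mem. Amer. Math. Soc. \textbf{59} (1986), no. 339, 99--130.

\bibitem[Wis21]{Wis21}
D. T. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Stud. \textbf{209}, Princeton Univ. Press, 2021.

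\end{thebibliography}

\end{document}
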